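\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{mathpazo,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{condition}{Condition}
\newtheorem{problem}{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}

\title{How Much Can a Convex Set Hide?\\
Estimators and Lower Bounds for Gaussians under Unknown Truncation}
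\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A sample is \emph{truncated} if it is recorded only when it falls in a survival set. A $d$-dimensional Gaussian can be estimated from polynomially many truncated samples when this set is known, and from no number of samples when it is unknown and arbitrary. A basic intermediate case is an unknown \emph{convex} set. There, to our knowledge, the best algorithms use $\exp(\widetilde O(\sqrt d))$ samples, and no superpolynomial lower bound is known.

In this paper, we show that the sample complexity is $\exp(\widetilde\Theta(d^{1/3}))$. We prove that $\exp(\Omega(d^{1/3}))$ samples are necessary to estimate the mean to a small constant error, even if the covariance is known and the set retains $99\%$ of the mass. We match this, up to logarithmic factors in the exponent, with a semidefinite program that estimates both the mean and the covariance and never learns the set. Its cost is quasi-polynomial in the inverse accuracy. For an unknown polytope, the same program runs in quasi-polynomial time in all parameters.

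Both bounds adapt an idea of Cai, Kalavasis, Mamali, Mehrotra, and Zampetakis from causal inference: write the observed density as a selection probability times an outcome density, and ask which pairs of factors have the same product.
\end{abstract}

\tableofcontents

\section{Introduction}

Many datasets contain only the units that passed some filter. Records of race horses omit the slow ones, a telescope misses faint objects, and a clinical study enrolls only eligible patients. Recovering the population from such data is the subject of truncated statistics, which goes back to Galton \cite{Gal97}; see \cite{Coh91}.

In the standard model, a point is drawn from $\cN(\mu,\Sigma)$ on $\R^d$ and is reported only if it lies in a \emph{survival set} $K$ of constant mass. The difficulty of estimating $(\mu,\Sigma)$ depends on what is known about $K$.
\begin{itemize}
\item[$\triangleright$] \emph{Known set.} Given a membership oracle for $K$, polynomial time and samples suffice \cite{DGTZ18}.
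\item[$\triangleright$] \emph{Arbitrary unknown set.} No sample size suffices, even when $d=1$ \cite{DGTZ18}.
\item[$\triangleright$] \emph{Structured unknown set.} Estimation is possible when $K$ has bounded VC dimension or bounded Gaussian surface area \cite{KTZ19,LMZ24}.
\end{itemize}
Convexity is a natural structure to assume, since it allows any number of unknown linear eligibility rules. For convex sets and constant accuracy, Kontonis, Tzamos, and Zampetakis \cite{KTZ19} obtained the bound $d^{O(\sqrt d)}$. This agrees with the cost of learning the convex set itself \cite{KOS08}. In contrast, merely detecting that a standard Gaussian has been truncated to a convex set takes $O(d)$ samples \cite{DNS23}. Parameter estimation could lie anywhere in between.

\begin{center}
\fbox{\parbox{0.74\linewidth}{\centering\emph{How many samples are needed to estimate a Gaussian\\ that has been truncated to an unknown convex set?}}}
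\end{center}

\noindent We show that the answer is at neither end of this range.

\subsection{Framework}

Our starting point is the work of Cai, Kalavasis, Mamali, Mehrotra, and Zampetakis \cite{CKMMZ25} on treatment effects. In their setting, the data reveal only the product $p\cdot\mathcal P$ of a generalized propensity score $p$ and an outcome density $\mathcal P$. They place the two factors in concept classes, and characterize identification by comparing pairs $(p,\mathcal P)$ that produce the same data. We use two of their conclusions.
\begin{itemize}
\item[$\triangleright$] \emph{Absorption.} If two densities have a bounded ratio, then fractional propensity scores can cancel the ratio, and the two densities cannot be told apart.
\item[$\triangleright$] \emph{Extrapolation.} If the propensity score does not depend on the outcome in a region of positive volume, then a polynomial log-density can be recovered there and extended to the whole space.
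\end{itemize}
A truncated Gaussian is such a product, with $p=\ind_K$. With infinite data the problem is trivial: $p$ is constant on $K$, so extrapolation applies. The finite-sample theorems of \cite{CKMMZ25} do not help, because convex sets have infinite VC dimension.

We therefore compare pairs \emph{at a given sample size}. With few samples, a random convex set behaves like a fractional propensity score, and absorption applies. With more samples, a region inside $K$ becomes visible, and extrapolation applies. Our results locate the transition.

\subsection{Main Results on Sample Complexity}

Throughout, $\alpha\in(0,1)$ is a fixed lower bound on the mass of $K$. Constants, including those in $O(\cdot)$, may depend on $\alpha$ and on nothing else.

\begin{theorem}[Lower Bound]\label{thm:lower}
There is an absolute constant $c>0$ with the following property. For every $\alpha\in(0,1)$ there are $\eps_0>0$ and $d_0$ such that, if $d\ge d_0$ and $n\le\exp(cd^{1/3})$, then no estimator using $n$ samples satisfies $|\widehat\mu-\mu|\le\eps_0$ with probability $2/3$ for all $\mu$ and all closed convex $K$ with $\cN(\mu,I)(K)\ge\alpha$. The same holds for estimating $\cN(\mu,I)$ within total variation distance $\eps_0$.
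\end{theorem}

\begin{theorem}[Upper Bound]\label{thm:upper}
For every $\eps\in(0,1)$, there is an algorithm that draws
\[
n=\exp\Big(O\big(d^{1/3}\log^{7/3}(2d/\eps)+\log^3(2d/\eps)\big)\Big)
\]
samples, performs $\mathrm{poly}(n)$ arithmetic operations, and has the following guarantee. For all $\mu$, all $\Sigma\succ0$, and all closed convex $K$ with $\cN(\mu,\Sigma)(K)\ge\alpha$, with probability at least $9/10$ it outputs a Gaussian within total variation distance $\eps$ of $\cN(\mu,\Sigma)$.
\end{theorem}

Hence, the sample complexity is $\exp(d^{1/3+o(1)})$ whenever $\eps\le\eps_0$ and $\log(1/\eps)=d^{o(1)}$. This holds whether or not $\Sigma$ is known.

\paragraph{Discussion.}
The exponent $1/3$ balances two effects. A convex set can be cut out by about $e^u$ constraints, each removing a fraction $e^{-u}$ of the mass. Such constraints cannot be resolved with $e^{o(u)}$ samples. However, they have little effect on points whose norm is below the typical value $\sqrt d$ by a relative amount much larger than $1/u$. Those points appear with frequency roughly $\exp(-d/u^2)$. The statistician can take the cheaper of the two routes, and their costs agree at $u=d^{1/3}$.

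\subsection{Application to Polytopes}

For polytopes, the same estimator can be run with much smaller parameters.

\begin{theorem}[Intersections of Halfspaces]\label{thm:poly}
If $K$ is promised to be an intersection of at most $m$ halfspaces, then Theorem~\ref{thm:upper} holds with $n=\exp\big(O(\log^4(2dm/\eps))\big)$.
\end{theorem}

\noindent\emph{Connections to Prior Work.}
For polytopes, polynomially many samples were known to suffice \cite{KTZ19}, so the point here is the running time. The general algorithms of \cite{KTZ19,LMZ24} have a power of $1/\eps$ in the exponent. For certain simple non-convex sets, statistical query algorithms cannot avoid this \cite{DKPZ24}. Theorem~\ref{thm:poly} shows that it can be avoided for polytopes.

\subsection{Related Work}

\subsubsection{Related Work in Truncated Statistics}

\paragraph{Unknown Survival Sets.}
The closest work is \cite{KTZ19}, which handles diagonal or nearly isotropic covariances. Lee, Mehrotra, and Zampetakis \cite{LMZ24} allow any covariance and other exponential families, and give polynomial-time algorithms for a single halfspace and for axis-aligned boxes; see also \cite{LMZ25}. The general algorithms in these papers approximate $\ind_K$ by a polynomial, and for convex sets they use degree at least of order $\sqrt d$. Our estimator only needs a polynomial that concentrates on some part of $K$.

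\paragraph{Selection with Bounded Odds.}
Gaussian estimation under a selection probability bounded away from zero is studied in \cite{MVBWS24,VPHK26}. In that model, information comes from the tails. A convex set can remove the tails in a given direction, and our lower bound uses this. The idea of imitating a fractional selection rule by a random set comes from the impossibility result of \cite{DGTZ18}, whose sets are far from convex.

\paragraph{Integration by Parts.}
Score matching on a known domain uses weights that vanish on the boundary \cite{Hyv07,LKW22}. Lasserre and Putinar \cite{LP15} use Stokes' formula to recover algebraic domains and exponential densities from exact moments. We keep the boundary term and use its sign. Extrapolation through the Carbery--Wright inequality appears in \cite{DGTZ18,DKTZ21}.

\subsubsection{Related Work in Gaussian Geometry}

A convex set has Gaussian surface area $O(d^{1/4})$ \cite{Bal93}, and Nazarov \cite{Naz03} showed that this is tight using random polytopes. Our hard instances are curved relatives of his. Lemma~\ref{lem:layer} is a version of his argument along outer normals, and of the anti-concentration bound for Gaussian maxima in \cite{CCK15}. The boundary term in Section~\ref{sec:iden} is a weighted form of the total convex influence of De, Nadimpalli, and Servedio \cite{DNS22}.

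\section{Preliminaries}\label{sec:prelim}

\begin{problem}[Estimation under Unknown Convex Truncation]
A mean $\mu\in\R^d$, a covariance $\Sigma\succ0$, and a closed convex set $K$ with $\cN(\mu,\Sigma)(K)\ge\alpha$ are unknown. Given i.i.d.\ samples from the law $P$ of $\cN(\mu,\Sigma)$ conditioned on $K$, estimate $\cN(\mu,\Sigma)$.
\end{problem}

We write $\gamma=\cN(0,I)$, $|\cdot|$ for the Euclidean norm, and $\norm{\cdot}$ for the norm of $L^2(\gamma)$. The letter $C$ denotes a constant that may change from line to line. For $\rho\in(0,1)$, let
\[
U_\rho F(x)=\E F\big(\rho x+\sqrt{1-\rho^2}\,Z\big),\qquad Z\sim\gamma .
\]

\begin{fact}[\cite{Jan97,CW01}]\label{fact}
The operator $U_\rho$ multiplies the degree-$j$ Hermite component of a function by $\rho^j$. There is an absolute constant $C_0\ge1$ such that every nonzero polynomial $f$ of degree at most $j$, where $j\ge1$, satisfies
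\[
\norm{\,|\nabla f|\,}\le\sqrt j\,\norm f,\qquad
\norm{f^2}\le3^j\norm f^2,\qquad
\gamma\{|f|\le t\norm f\}\le C_0\,j\,t^{1/j}\quad\text{for all }t>0 .
\]
\end{fact}

We need the following consequences, which are proved in Appendix~\ref{app:poly}. Put $B=1+\alpha^{-1/2}$.

\begin{lemma}\label{lem:poly}
Let $\gamma(K)\ge\alpha$ and $|o|\le B$, and let $f$ be a polynomial of degree at most $j$, where $j\ge1$.
\begin{enumerate}
\item $\norm{(1+|x|^2)f}+\norm{(1+|x|)\,|\nabla f|}\le C(d+j)\norm f$.
\item $\int_Kf^2\dd\gamma\ge\omega_j\norm f^2$, where $\omega_j=\frac\alpha2\big(\frac{\alpha}{2C_0j}\big)^{2j}$. Moreover, there is $b=b(\alpha)\in(0,1)$ such that $\int_K|f|\dd\gamma\ge5b\norm f$ whenever $j\le2$.
\item Let $\Delta(x)=x^\top Ax+\ip vx+\Delta(0)$, with $A$ symmetric and $\Delta(o)=0$. Then $\norm A_F$, $|v|$, $|\Delta(0)|$, and $|\tr A|$ are all at most $C\norm\Delta$. In particular, $|\Delta(x)|\le C\norm\Delta(1+|x|^2)$.
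\end{enumerate}
\end{lemma}

The constant $b$ is fixed for the rest of the paper.

\section{Proof of the Lower Bound and Overview of the Estimator}

We prove Theorem~\ref{thm:lower} in three steps and then describe our estimator. The notation of Sections~\ref{sec:pairs}--\ref{sec:indist} is local to those sections.

\subsection{Two Pairs with the Same Product}\label{sec:pairs}

Let $D=d-1$ and $u=D^{1/3}$. Write a point as $x=(t,y)\in\R\times\R^D$, and put
\[
\widehat y=\frac{y}{|y|},\qquad z=z(y)=u\Big(\frac{|y|}{\sqrt D}-1\Big).
\]
Let $\beta=(1-\alpha)/30$. Choose $T$ so that a normal variable with unit variance and mean in $[-1,1]$ leaves $[-T,T]$ with probability at most $\beta$. On the rectangle $|t|\le T$, $|z|\le1$, define
\[
h_0(t,z)=t^2+z^2+4z-T^2-5-\log(2/\beta),\qquad H_\pm=e^{h_0}\pm\xi t,\qquad h_\pm=\log H_\pm ,
\]
where $\xi>0$ is chosen next.

We have $e^{h_0}\le\beta/2$. The function $z-h_0$ has Hessian $-2I$, and its derivative in $z$ is $-2z-3\le-1$. As $\xi\to0$, the functions $h_\pm$ converge to $h_0$ in $C^2$ on the rectangle. So we can fix $\xi=\xi(\alpha)\in(0,1]$ such that, on the rectangle,
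\begin{equation}\label{eq:h}
0<H_\pm\le\beta,\qquad \nabla^2(z-h_\pm)\preceq-I,\qquad \partial_z(z-h_\pm)\le-\tfrac12 .
\end{equation}

Let $\gamma_\pm=\cN\big((\pm\xi,0),I\big)$, with density $\varphi_\pm$, and let $\varphi$ be the density of $\gamma$. Let $\cR$ be the set of points with $|t|\le T$ and $|z|\le1$. The propensity scores $e^{-H_\pm}$ absorb the difference between the two Gaussians:
\begin{equation}\label{eq:product}
e^{-H_+(x)}\varphi_+(x)=e^{-H_-(x)}\varphi_-(x)=e^{-\xi^2/2}\exp\big(-e^{h_0(t,z)}\big)\varphi(x)\qquad\text{for }x\in\cR .
\end{equation}
Let $J$ be the integral of this common function over $\cR$, and let $Q$ be the corresponding probability density on $\cR$.

Concentration of the Gaussian norm \cite[Theorem 3.1.1]{Ver18} gives an absolute constant $c_1>0$ with
\begin{equation}\label{eq:shell}
\gamma_\pm\{|z|>1\}\le2e^{-c_1D/u^2}=2e^{-c_1u}.
\end{equation}
Thus $J\ge e^{-\beta}(1-2\beta)\ge1-3\beta$ for large $d$.

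\subsection{Realizing the Propensity Scores by Convex Sets}

On the rectangle, define
\[
\Gamma_\pm(t,z)=\sqrt D\Big(1+\frac zu\Big)\big(u-h_\pm(t,z)\big)
=\sqrt D\Big(u+(z-h_\pm)-\frac{zh_\pm}{u}\Big).
\]
The term $zh_\pm/u$ is $O(1/u)$ in $C^2$. By \eqref{eq:h}, for large $d$ the function $\Gamma_\pm$ is positive, concave, and decreasing in $z$. The function $\max\{z(y),-1\}$ is convex in $y$. Hence
\[
(t,y)\longmapsto\Gamma_\pm\big(t,\max\{z(y),-1\}\big)
\]
is concave on the convex cylinder $\mathcal C=\{|t|\le T,\ z(y)\le1\}$.

Let $V=\sqrt{2E}\,Z$, where $E$ is standard exponential and $Z\sim\cN(0,I_D)$ is independent of it. For a unit vector $e$, the variable $\ip Ve$ has characteristic function $1/(1+s^2)$. It is therefore standard Laplace:
\[
\Pr[\ip Ve>s]=\tfrac12e^{-s}\qquad\text{for }s\ge0 .
\]
Let $\nu$ be $2e^u$ times the law of $V$, and let $\Pi$ be a Poisson process on $\R^D$ with intensity $\nu$. Define
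\[
K_\pm=\Big\{(t,y)\in\mathcal C:\ \ip vy\le\Gamma_\pm\big(t,\max\{z(y),-1\}\big)\text{ for all }v\in\Pi\Big\}.
\]
This set is closed and convex. Since $\Pi$ is almost surely finite, it also contains a neighborhood of the origin.

From now on, fix a sign and omit it. A point $x\in\cR$ lies in $K$ exactly when $\Pi$ misses the halfspace
\[
S_x=\{v:\ip v{\widehat y}>u-h(x)\}.
\]

\begin{claim}\label{clm:cuts}
For $x\in\cR$, we have $\nu(S_x)=H(x)$. If $x,x'\in\cR$ satisfy $\ip{\widehat y}{\widehat y'}\le1/8$, then $\nu(S_x\cap S_{x'})\le e^{-u/3}$.
\end{claim}

\begin{proof}
The Laplace tail gives $\nu(S_x)=e^ue^{-(u-h(x))}=H(x)$. Since $h\le0$, every $v\in S_x\cap S_{x'}$ has $\ip v{\widehat y+\widehat y'}>2u$. Also $|\widehat y+\widehat y'|\le3/2$. Hence $\nu(S_x\cap S_{x'})\le e^ue^{-4u/3}$.
\end{proof}

In particular, $\Pr[x\in K]=e^{-H(x)}$ on $\cR$, so $\E\gamma_\pm(K_\pm)\ge J\ge1-3\beta$. By Markov's inequality,
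\begin{equation}\label{eq:mass}
\Pr[\gamma_\pm(K_\pm)<\alpha]\le\frac{3\beta}{1-\alpha}=\frac1{10}.
\end{equation}

\subsection{The Two Experiments Are Indistinguishable}\label{sec:indist}

Draw $K_\pm$ once, and then draw $n$ i.i.d.\ points from $\gamma_\pm$ conditioned on $K_\pm$. Let $M_\pm$ be the joint law of these points.

\begin{claim}\label{clm:tv}
There is an absolute constant $c>0$ such that $d_{\mathrm{TV}}(M_+,M_-)\le1/10$ whenever $d$ is large and $n\le\exp(cd^{1/3})$.
\end{claim}

\begin{proof}
Fix $x_1,\dots,x_n\in\cR$, and let $\cE$ be the event that they all lie in $K_\pm$. Then
\[
\Pr[\cE]=\exp\Big(-\nu\Big(\bigcup_iS_{x_i}\Big)\Big)\ge\prod_ie^{-H(x_i)} .
\]
Given $\cE$, the process $\Pi$ is Poisson with intensity $\nu$ restricted to the complement of $\bigcup_iS_{x_i}$.

Take $c<\min\{1/6,c_1\}$, so that $ne^{-u/3}\le1$ for large $d$. If $x'\in\cR$ satisfies $\ip{\widehat y'}{\widehat y_i}\le1/8$ for all $i$, then Claim~\ref{clm:cuts} gives
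\[
\Pr[x'\in K_\pm\mid\cE]\le\exp\big(-H(x')+ne^{-u/3}\big)\le e^{-H(x')}+2ne^{-u/3}.
\]
For $x'\sim\gamma_\pm$, the direction $\widehat y'$ is uniform on the sphere. So $\ip{\widehat y'}{\widehat y_i}>1/8$ has probability at most $e^{-D/128}$ for each $i$ \cite[Lemma 2.2]{Bal97}. Points with $|t|>T$ never lie in $K_\pm$. Integrating over $x'$ and using \eqref{eq:shell}, we obtain
\[
\E[\gamma_\pm(K_\pm)\mid\cE]\le J+\zeta,\qquad\text{where}\quad \zeta=2ne^{-u/3}+ne^{-D/128}+2e^{-c_1u}.
\]
By Jensen's inequality and \eqref{eq:product}, the density of $M_\pm$ at $(x_1,\dots,x_n)$ is
\[
\prod_i\varphi_\pm(x_i)\cdot\Pr[\cE]\cdot\E\big[\gamma_\pm(K_\pm)^{-n}\mid\cE\big]
\ \ge\ \Big(\frac J{J+\zeta}\Big)^n\prod_iQ(x_i).
\]
Our choice of $c$ gives $n\zeta\to0$ as $d\to\infty$. So, for large $d$, both $M_+$ and $M_-$ dominate $\frac9{10}Q^{\otimes n}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
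Let $\eps_0=\xi/5$. The means of $\gamma_+$ and $\gamma_-$ are $2\xi$ apart, and their total variation distance is at least $\xi/2$. So an estimator of either kind yields a test between $M_+$ and $M_-$. By \eqref{eq:mass}, each of its two error probabilities is at most $1/3+1/10$. Their sum is below $9/10$, which contradicts Claim~\ref{clm:tv}.
\end{proof}

\subsection{Overview of the Estimation Algorithm}

\paragraph{Hurdles in Learning the Set.}
One would like to find a region inside $K$ and fit a Gaussian there. However, the convex hull of the samples has negligible mass, and learning a general convex set takes $2^{\Omega(\sqrt d)}$ examples \cite{KOS08}. We let the region appear only in the analysis.

\paragraph{Our Approach.}
We can find one point $o\in K$, namely an empirical mean. Dilating $K$ about $o$ can only enlarge it. Differentiating this inclusion shows that the quadratic
\[
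\ell^\star(x)=(x-o)^\top\Sigma^{-1}(x-\mu)
\]
satisfies, for every polynomial $p$,
\begin{equation}\label{eq:ineq}
\E_P[\ell^\star p^2]\le\E_P\big[\ip{x-o}{\nabla(p^2)}+d\,p^2\big].
\end{equation}
These inequalities do not mention $K$, and they are linear in $(\Sigma^{-1},\Sigma^{-1}\mu)$. Our estimator is the quadratic of largest mean that satisfies them for all $p$ of low degree.

To rule out a wrong candidate $\ell$, we construct a polynomial $p$ whose square concentrates on the part of $K$ where $\ell$ exceeds $\ell^\star$, away from the boundary. For this $p$, inequality \eqref{eq:ineq} is almost tight, and so $\ell$ violates it. Degree $\widetilde O(d^{1/3})$ suffices because we place $p^2$ on points of unusually small norm.

\section{Identification from Low-Degree Moments}\label{sec:iden}

In this section, the Gaussian is $\gamma$, the set $K$ is closed and convex with $\gamma(K)\ge\alpha$, and $o\in K$ satisfies $|o|\le B$. Thus $\ell^\star(x)=\ip{x-o}x$. Define
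\[
\cL w=\ip{x-o}{\nabla w}+(d-\ell^\star)w,\qquad \cB(w)=\int_K\cL w\dd\gamma .
\]

\begin{lemma}[Sign of the Boundary Term]\label{lem:sign}
Let $w$ be $C^1$, with $w$ and $\nabla w$ of at most polynomial growth. If $w\ge0$ outside $K$, then $\cB(w)\ge0$.
\end{lemma}

\begin{proof}
Let $\varphi$ be the density of $\gamma$, and let $K(t)=o+t(K-o)$. Then
\[
\int_{K(t)}w\dd\gamma=\int_Kt^d\,(w\varphi)\big(o+t(x-o)\big)\dd x .
\]
The derivative of the right side at $t=1$ is $\cB(w)$. For $t\ge1$, convexity gives $K(t)\supseteq K$, so the left side is at least its value at $t=1$.
\end{proof}

Taking $w=p^2$ proves \eqref{eq:ineq}.

\subsection{A Sufficient Condition}

Let $K_\delta$ be the set of points whose closed $\delta$-ball is contained in $K$.

\begin{condition}[Margin Condition]\label{cond}
The set $K$ satisfies the margin condition with parameters $(\lambda,\delta)$ if
\[
\gamma\{x\in K:\lambda x\notin K_\delta\}\le b^2/4 .
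\]
\end{condition}

We use three parameters: a shrinkage $\theta\in[0,\theta_0]$, a margin $\delta\in(0,1]$, and a precision $L\ge L_0$. Here $\theta_0$ is a sufficiently small constant and $L_0$ is a sufficiently large one. They determine
\begin{equation}\label{eq:params}
\begin{gathered}
\sigma^2=\frac{\delta^2}{8L},\qquad \rho^2=1-\sigma^2,\qquad a=1+\theta\sigma^2,\qquad s^2=\frac{a\sigma^2}{\rho^2},\\
\lambda_1^2=\frac a{a+2\theta\rho^2},\qquad \lambda^2=\lambda_1^2+s^2,\qquad k=\Big\lceil\theta^2d+\frac{2L}{\sigma^2}\Big\rceil .
\end{gathered}
\end{equation}
Note that $\sigma\le s\le2\sigma$, that $\lambda_1\le1$, and that $\lambda=1-\theta+O(\theta^2+\sigma^2)$.

\begin{proposition}[Separating a Wrong Candidate]\label{prop:witness}
Suppose that $K$ satisfies Condition~\ref{cond} with $(\lambda,\delta)$ as in \eqref{eq:params}. Let $\Delta$ be a polynomial of degree at most $2$ with $\Delta(o)=0$, $\norm\Delta=1$, and $\int_K\Delta\dd\gamma\ge-b$. Then there is a polynomial $p$ of degree at most $k$, with $\norm p\le1$, such that
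\[
\int_K\Delta p^2\dd\gamma\ge\frac{b^5}{16}-C_1(d+k)e^{-L}
\qquad\text{and}\qquad
\cB(p^2)\le C_1(d+k)e^{-L},
\]
where $C_1\ge1$ depends only on $\alpha$.
\end{proposition}

\begin{proof}
Write $\Delta(x)=x^\top Ax+\ip vx+\Delta(0)$. Its coefficients and $\tr A$ are bounded by Lemma~\ref{lem:poly}(3).

\medskip\noindent\emph{Step 1: a region where $\Delta$ is positive.}
By Lemma~\ref{lem:poly}(2), $\int_K\max\{\Delta,0\}\dd\gamma\ge(5b-b)/2=2b$. By Cauchy--Schwarz, the same integral is at most $b+\gamma(K\cap\{\Delta\ge b\})^{1/2}$. Hence $\gamma(K\cap\{\Delta\ge b\})\ge b^2$.

Let $S=K_\delta\cap\{\Delta\ge b/2\}$, and let $X\sim\gamma$. We have
\[
\norm{\Delta(\lambda\,\cdot)-\Delta}\le|\lambda^2-1|\,\norm{x^\top Ax}+|\lambda-1|\,|v|\le C(\theta+\sigma^2).
\]
For small $\theta_0$ and large $L_0$, Chebyshev's inequality shows that $|\Delta(\lambda X)-\Delta(X)|>b/2$ with probability at most $b^2/4$. Together with Condition~\ref{cond}, this gives
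\begin{equation}\label{eq:Smass}
\Pr[\lambda X\in S]\ge b^2/2 .
\end{equation}

\medskip\noindent\emph{Step 2: a smooth weight and its polynomial approximation.}
Let
\[
F(y)=\ind\{ay/\rho\in S\}\,e^{-\theta|y|^2/2},\qquad G=U_\rho F .
\]
Completing the square gives $G=Wg$, where
\[
W(x)=a^{-d/2}\exp\Big(-\frac{\theta\rho^2|x|^2}{2a}\Big),\qquad g(x)=\Pr[x+sZ\in S],\quad Z\sim\gamma .
\]
The probability measure $W^2\gamma/\norm W^2$ is $\gamma_1=\cN(0,\lambda_1^2I)$. Moreover,
\[
\norm W^2=\big(1+2\theta+\theta^2\sigma^2(1+\rho^2)\big)^{-d/2},\qquad \norm F^2\le(1+2\theta)^{-d/2}.
\]
Therefore $\norm F\le e^{\theta^2\sigma^2d/2}\norm W$.

Let $q$ be the projection of $G$ onto polynomials of degree at most $k$, and let $r=G-q$. Then $\norm q\le\norm G\le\norm W$. Since $\rho\le e^{-\sigma^2/2}$, the choice of $k$ gives
\begin{equation}\label{eq:tail}
\norm r\le\rho^k\norm F\le e^{-L}\norm W .
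\end{equation}
We will take $p=q/\norm W$.

\medskip\noindent\emph{Step 3: the weight is small outside $K$.}
Let $x\notin K$. There is a unit vector $e$ such that $\ip ey\le\ip ex$ on $K$. Then $\ip ey\le\ip ex-\delta$ on $K_\delta\supseteq S$. Hence
\begin{equation}\label{eq:outside}
g(x)\le\Pr[s\ip eZ\le-\delta]\le e^{-\delta^2/(2s^2)}\le e^{-L}.
\end{equation}

\medskip\noindent\emph{Step 4: the weight detects $\Delta$.}
Let $Y\sim\gamma_1$ be independent of $Z$. Then $Y+sZ$ has the law of $\lambda X$. By \eqref{eq:Smass}, $\E g(Y)\ge b^2/2$, and so $\E g(Y)^2\ge b^4/4$. Since $\Delta\ge b/2$ on $S$,
\[
g(x)\Delta(x)\ge\tfrac b2\,g(x)-\E_Z|\Delta(x+sZ)-\Delta(x)| .
\]
The error term is small on average:
\[
\E|\Delta(Y+sZ)-\Delta(Y)|=\E\big|2sY^\top AZ+s^2Z^\top AZ+s\ip vZ\big|\le Cs .
\]
Multiply the pointwise inequality by $g(x)\in[0,1]$ and integrate. For large $L_0$, we get
\[
\int\Delta g^2\dd\gamma_1\ge b^5/8-Cs\ge b^5/16 .
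\]
The bounds on the coefficients of $\Delta$ also give $\int\Delta^2\dd\gamma_1\le C$. So \eqref{eq:outside} implies
\[
\int_K\Delta G^2\dd\gamma\ge\big(b^5/16-Ce^{-2L}\big)\norm W^2 .
\]
Finally, by \eqref{eq:tail} and parts (1) and (3) of Lemma~\ref{lem:poly},
\[
\Big|\int_K\Delta(G^2-q^2)\dd\gamma\Big|\le\norm r\big(\norm{\Delta G}+\norm{\Delta q}\big)\le C(d+k)e^{-L}\norm W^2 .
\]
This proves the first inequality.

\medskip\noindent\emph{Step 5: the boundary term is small.}
Put $\mathcal Df=2\ip{x-o}{\nabla f}+(d-\ell^\star)f$. Then $\cL(f^2)=f\,\mathcal Df$, so $\cB(f^2)\le\norm f\norm{\mathcal Df}$. By \eqref{eq:outside}, we have $q^2\le2e^{-2L}W^2+2r^2$ outside $K$. Applying Lemma~\ref{lem:sign} to the difference of the two sides gives
\[
\cB(q^2)\le2e^{-2L}\norm W\norm{\mathcal DW}+2\norm r\big(\norm{\mathcal DG}+\norm{\mathcal Dq}\big).
\]
We bound the three norms in turn.
\begin{itemize}
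\item Since $|\mathcal DW|\le C(d+|x|^2)W$, we have $\norm{\mathcal DW}\le Cd\norm W$.
\item We have $\mathcal DG=g\,\mathcal DW+2W\ip{x-o}{\nabla g}$ and $\nabla g(x)=s^{-1}\E[Z\,\ind\{x+sZ\in S\}]$. Thus $|\nabla g|\le1/s\le\sqrt k$, and $\norm{\mathcal DG}\le C(d+\sqrt{dk})\norm W$.
\item Lemma~\ref{lem:poly}(1) gives $\norm{\mathcal Dq}\le C(d+k)\norm W$.
\end{itemize}
With \eqref{eq:tail}, these yield $\cB(q^2)\le C(d+k)e^{-L}\norm W^2$.
\end{proof}

It remains to verify Condition~\ref{cond}. We use the following bound, proved in Appendix~\ref{app:layer}.

\begin{lemma}[Mass of a Boundary Layer]\label{lem:layer}
Let $R\ge0$, and let $\psi(x)=\sup_i(\ip{e_i}x-h_i)$ for any family of unit vectors $e_i$ and real numbers $h_i\le R$. Then $\gamma\{-w<\psi\le0\}\le9w(R+1)$ for every $w>0$.
\end{lemma}

\subsection{Scenario I: Arbitrary Convex Sets}

\begin{lemma}\label{lem:convex}
Let $\theta=\min\{\theta_0,(L^2/d)^{1/3}\}$ and $\delta=b\sqrt\theta/20$. Then $K$ satisfies Condition~\ref{cond} with $(\lambda,\delta)$ as in \eqref{eq:params}, and $k\le C(d^{1/3}L^{4/3}+L^2)$.
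\end{lemma}

\begin{proof}
Here $\sigma^2\le\theta/L$. For small $\theta_0$ and large $L_0$, the number $\tau=1-\lambda$ lies in $[\theta/2,2\theta]$, and we have $\tau\le1/2$ and $2\tau(B+\delta)\le\delta$.

For a unit vector $e$, let $h(e)=\sup_{y\in K}\ip ey$. Since $o\in K$, we have $h(e)\ge-B$. Suppose that $x\in K$ and $\lambda x\notin K_\delta$. Then some unit vector $e$ satisfies
\[
\lambda\ip ex>h(e)-\delta\qquad\text{and}\qquad\ip ex\le h(e).
\]
These inequalities have two consequences. First, $\lambda h(e)>h(e)-\delta$, so $h(e)<\delta/\tau$. Second, $\ip ex>-2(B+\delta)$, and hence
\[
\ip ex>h(e)-\delta+\tau\ip ex\ge h(e)-2\delta .
\]
So $x$ lies in the layer $\{-2\delta<\psi\le0\}$, where $\psi(x)$ is the supremum of $\ip ex-h(e)$ over all $e$ with $h(e)<\delta/\tau$. By Lemma~\ref{lem:layer}, the mass of this layer is at most
\[
18\delta\Big(\frac\delta\tau+1\Big)\le\frac{36b^2}{400}+\sqrt{\theta_0}\le\frac{b^2}4 .
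\]
Finally, $\theta^2d\le L^2/\theta$ and $2L/\sigma^2=16L^2/\delta^2\le CL^2/\theta$. This gives the bound on $k$.
\end{proof}

\subsection{Scenario II: Intersections of Halfspaces}

For a polytope, no shrinkage is needed.

\begin{lemma}\label{lem:polytope}
Let $K=\bigcap_{i\le m}\{x:\ip{e_i}x\le h_i\}$, where the $e_i$ are unit vectors. Put
\[
\theta=0,\qquad R=1+\sqrt{8\log(8m/b^2)},\qquad\delta=\frac{b^2}{144(R+1)} .
\]
Then $K$ satisfies Condition~\ref{cond} with $(\lambda,\delta)$ as in \eqref{eq:params}, and $k\le CL^2\log(2m)$.
\end{lemma}

\begin{proof}
Here $\lambda=1/\rho\in[1,2]$. If $x\in K$ and $\lambda x\notin K_\delta$, then $\ip{e_i}x>\rho(h_i-\delta)$ for some $i$. The indices with $h_i>R$ account for mass at most $me^{-(R-1)^2/8}=b^2/8$. For an index with $h_i\le R$, we have
\[
\rho(h_i-\delta)\ge h_i-\delta-\sigma^2R\ge h_i-2\delta .
\]
By Lemma~\ref{lem:layer}, these indices account for mass at most $18\delta(R+1)=b^2/8$. Finally, $k=\lceil16L^2/\delta^2\rceil$.
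\end{proof}

\section{Estimation in Scenarios I and II}

We return to general $(\mu,\Sigma)$ and state the algorithm.

\begin{center}
\fbox{\parbox{0.93\linewidth}{
\textbf{Algorithm 1.} \emph{Input:} a degree $k$, a tolerance $\eta$, and $2n$ samples from $P$.
\begin{enumerate}
\item Let $o$ be the mean of the first $n$ samples. Let $\E_n$ denote the average over the other $n$.
\item Consider quadratics $\ell(x)=(x-o)^\top(Mx-v_0)$, with $M$ symmetric and $v_0\in\R^d$. Maximize $\E_n[\ell]$, to additive error $\eta$, subject to
\[
\E_n[\ell p^2]\le\E_n\big[\ip{x-o}{\nabla(p^2)}+(d+\eta)p^2\big]\quad\text{for all $p$ of degree at most $k$.}
\]
\item Return $\cN(M^{-1}v_0,M^{-1})$.
\end{enumerate}}}
\end{center}

Both sides of the constraint are quadratic forms in the coefficients of $p$, and the left side is linear in $(M,v_0)$. So Step 2 is a semidefinite program.

\begin{theorem}[Estimation under the Margin Condition]\label{thm:est}
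Let $\eta$ be at most a sufficiently small constant. Choose parameters as in \eqref{eq:params} with $C_1(d+k)e^{-L}\le\eta$. Suppose that $\Sigma^{-1/2}(K-\mu)$ satisfies Condition~\ref{cond} with $(\lambda,\delta)$. For a suitable $n=(dk)^{O(k)}$, with probability at least $0.98$, Algorithm 1 returns a Gaussian within total variation distance $C\eta$ of $\cN(\mu,\Sigma)$. It can be implemented with $\mathrm{poly}(n)$ arithmetic operations.
\end{theorem}

\begin{proof}
The program is equivariant under invertible affine maps. So we may assume that $\mu=0$ and $\Sigma=I$.

\medskip\noindent\emph{The center.}
The density of $P$ with respect to $\gamma$ is at most $1/\alpha$. Hence $|\E_Px|\le\alpha^{-1/2}$ and $\E|o-\E_Px|^2\le d/(\alpha n)$. If $n\ge100d/\alpha$, then $|o|\le B$ with probability at least $0.99$. Also $o\in K$, by convexity. We condition on such an $o$, so that Section~\ref{sec:iden} applies.

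\medskip\noindent\emph{Uniform accuracy of the moments.}
Let $N=\binom{d+2k+2}{d}$, and let $f_1,\dots,f_N$ be an orthonormal basis, in $L^2(\gamma)$, of the polynomials of degree at most $2k+2$. Then
\[
\E\sum_{i\le N}(\E_nf_i-\E_Pf_i)^2\le\frac N{\alpha n}.
\]
So, for $\zeta\in(0,1)$ and $n\ge100N/(\alpha\zeta^2)$, with probability at least $0.99$,
\begin{equation}\label{eq:unif}
|\E_nf-\E_Pf|\le\zeta\norm f\qquad\text{for all $f$ of degree at most $2k+2$.}
\end{equation}
Let $p$ have degree at most $k$, and let $\Delta$ be a quadratic with $\Delta(o)=0$ and $\norm\Delta=1$. By Fact~\ref{fact} and Lemma~\ref{lem:poly}, each of $p^2$, $\cL(p^2)$, and $\Delta p^2$ has norm at most $C_2(d+k)3^k\norm p^2$, for a constant $C_2\ge1$. Set
\[
\zeta_1=\frac{\eta\,\omega_k}4,\qquad\zeta=\frac{\zeta_1}{C_2(d+k)3^k}.
\]
Then the empirical mean of each of these three polynomials is within $\zeta_1\norm p^2$ of its mean under $P$. Since $k\ge L\ge\log(1/\eta)$, the required sample size is $(dk)^{O(k)}$.

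\medskip\noindent\emph{The truth is feasible.}
The constraint in Step 2 can be written as
\begin{equation}\label{eq:constraint}
\E_n[(\ell-\ell^\star)p^2]\le\E_n[\cL(p^2)]+\eta\,\E_n[p^2].
\end{equation}
By Lemma~\ref{lem:sign} and Lemma~\ref{lem:poly}(2), its right side is at least
\begin{equation}\label{eq:slack}
\big(-\zeta_1+\eta(\omega_k-\zeta_1)\big)\norm p^2\ge\tfrac12\eta\,\omega_k\norm p^2 .
\end{equation}
So $\ell^\star$ is feasible.

\medskip\noindent\emph{Accuracy of the solution.}
Let $\ell$ be any feasible point with $\E_n\ell\ge\E_n\ell^\star-\eta$, and put $t=\norm{\ell-\ell^\star}$. We claim that $t\le C\eta$. We may assume that $t\ge2\eta/b$.

Let $\Delta=(\ell-\ell^\star)/t$. Then $\Delta(o)=0$, and \eqref{eq:unif} gives $\E_P\Delta\ge-b/2-\zeta\ge-b$. Thus $\int_K\Delta\dd\gamma\ge-b$. Let $p$ be the polynomial from Proposition~\ref{prop:witness}. If $\eta\le b^5/32$, then
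\[
\E_n[\Delta p^2]\ge\frac{b^5}{32}-\zeta_1\ge\frac{b^5}{64}
\]
and
\[
\E_n[\cL(p^2)]+\eta\,\E_n[p^2]\le\frac\eta\alpha+\zeta_1+\eta\Big(\frac1\alpha+\zeta_1\Big)\le\frac{3\eta}\alpha .
\]
Now \eqref{eq:constraint} gives $t\le192\eta/(\alpha b^5)$, as claimed.

The quadratic part of $\ell-\ell^\star$ has matrix $M-I$, and its linear part has coefficient vector $-(M-I)o-v_0$. By Lemma~\ref{lem:poly}(3), $\norm{M-I}_F+|v_0|\le C\eta$. For small $\eta$, the matrix $M$ is therefore positive definite, and
\[
\mathrm{KL}\big(\gamma\,\|\,\cN(M^{-1}v_0,M^{-1})\big)=\tfrac12\big(\tr M-d-\log\det M+v_0^\top M^{-1}v_0\big)\le C\eta^2 .
\]
Pinsker's inequality gives the claimed error.

\medskip\noindent\emph{Running time.}
By \eqref{eq:unif}, Fact~\ref{fact}, and Lemma~\ref{lem:poly}(2), the computable norm $(\E_n\ell^2)^{1/2}$ is within constant factors of $\norm\ell$ on quadratics. Since $\norm{\ell^\star}\le Cd$, we may restrict the program to a ball of radius $O(d)$ in this norm. By \eqref{eq:slack}, the feasible set contains a ball of radius $\Omega(\zeta)$ around $\ell^\star$. A violated constraint can be found by testing a matrix of order at most $n$ for positive semidefiniteness. The ellipsoid method \cite{GLS88} therefore solves Step 2 with $\mathrm{poly}(n)$ operations.
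\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:upper} and~\ref{thm:poly}]
Let $\eta$ be a sufficiently small constant multiple of $\eps$, and let $C_3$ be a sufficiently large constant.

For Theorem~\ref{thm:upper}, take $L=C_3\log(2d/\eta)$ and use the parameters of Lemma~\ref{lem:convex}. (The lemma applies because the mean of the standardized truncated law is a point of the standardized set with norm at most $B$.) Then $k\le CdL^2$, so $C_1(d+k)e^{-L}\le\eta$. Theorem~\ref{thm:est} applies with
\[
\log n=O(k\log(dk))=O(d^{1/3}L^{7/3}+L^3).
\]

For Theorem~\ref{thm:poly}, take $L=C_3\log(2dm/\eta)$ and use the parameters of Lemma~\ref{lem:polytope}. Then $k\le CL^3$, so again $C_1(d+k)e^{-L}\le\eta$. Now $\log n=O(L^4)$.
\end{proof}

\section{Conclusion}

Estimating a Gaussian under an unknown convex truncation takes $\exp(\widetilde\Theta(d^{1/3}))$ samples. This is far more than is needed to detect the truncation, and far less than is needed to learn a convex set. Below this threshold, convex sets can imitate fractional propensity scores that cancel a shift of the mean. Above it, moment inequalities locate enough of the interior of the set to extrapolate.

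Our two bounds differ by logarithmic factors in the exponent, and we have not determined the optimal dependence on $\eps$ or $\alpha$. We also do not know whether the running time for polytopes can be made polynomial.

\appendix

\section{Proofs Omitted from Sections~\ref{sec:prelim} and~\ref{sec:iden}}

\subsection{Proof of Lemma~\ref{lem:poly} (Gaussian Polynomials)}\label{app:poly}

\emph{Part 1.} Gaussian integration by parts and Fact~\ref{fact} give
\[
\norm{\,|x|f}^2=d\norm f^2+2\,\E_\gamma\big[f\ip x{\nabla f}\big]\le d\norm f^2+2\sqrt j\,\norm f\,\norm{\,|x|f}.
\]
Hence $\norm{\,|x|f}\le(\sqrt d+2\sqrt j)\norm f$. Apply this bound to each $x_if$ and to each $\partial_if$, and sum the squares over $i$. This bounds $\norm{\,|x|^2f}$ and $\norm{\,|x|\,|\nabla f|\,}$ by $C(d+j)\norm f$.

\medskip\noindent\emph{Part 2.} Let $t=(\alpha/(2C_0j))^j$. By Fact~\ref{fact}, we have $|f|\ge t\norm f$ on a subset of $K$ of mass at least $\alpha/2$. Both inequalities follow, with $5b=\frac\alpha2\big(\frac\alpha{4C_0}\big)^2$.

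\medskip\noindent\emph{Part 3.} The variance of $\Delta$ under $\gamma$ is $2\norm A_F^2+|v|^2$, and this is at most $\norm\Delta^2$. From $\Delta(o)=0$ we get $|\Delta(0)|\le B^2\norm A_F+B|v|$. Finally, $\tr A=\E_\gamma\Delta-\Delta(0)$. \qed

\subsection{Proof of Lemma~\ref{lem:layer} (Mass of a Boundary Layer)}\label{app:layer}

Suppose first that the family is finite. We may assume that the $e_i$ are distinct, by keeping only the smallest $h_i$ for each direction. Partition the layer $E=\{-w<\psi\le0\}$ into sets $E_i$, according to the first index that attains the maximum.

Let $x\in E_i$, and let $j\ge1$ be an integer. Since $\ip{e_l}{e_i}<1$ for $l\ne i$, the index $i$ is the unique maximizer at $x+jwe_i$. Moreover,
\[
\psi(x+jwe_i)=\psi(x)+jw\in\big((j-1)w,\,jw\big].
\]
So the translates $E_i+jwe_i$ are pairwise disjoint over all pairs $(i,j)$.

Let $J=\lfloor1/(w(R+1))\rfloor$. If $J=0$, the bound is trivial. Otherwise, take $j\le J$ and $x\in E_i$. Since $\ip{e_i}x\le h_i\le R$, the standard Gaussian density satisfies
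\[
\varphi(x+jwe_i)\ge\varphi(x)\exp\big(-jwR-j^2w^2/2\big)\ge e^{-3/2}\varphi(x).
\]
Summing over all translates gives $Je^{-3/2}\gamma(E)\le1$. Since $J\ge1/(2w(R+1))$, we obtain
\[
\gamma(E)\le2e^{3/2}w(R+1)\le9w(R+1).
\]

For an infinite family, choose a countable dense subset of the pairs $(e_i,h_i)$. It defines the same function $\psi$. Let $\psi_N$ be the maximum over its first $N$ members, so that $\psi_N$ increases to $\psi$. If $-w<\psi(x)\le0$, then $-w<\psi_N(x)\le0$ for all large $N$. Fatou's lemma completes the proof. \qed

\end{document}
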